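\documentclass[aps,prl,preprint]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\claim}[2]{\medskip\noindent\textbf{#1.} \emph{#2}\medskip}

\begin{document}
\title{Worst-Case Structural Vulnerability of Power Grids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The vulnerability of a power grid is usually estimated by removing substations according
to a fixed rule, such as highest load first. This bounds the worst case from one side
only, and the bound can be arbitrarily poor. In this paper we determine the worst case
itself, to any prescribed relative accuracy in the number of failures. We consider networks
that are planar or exclude a fixed minor, possibly after small neighborhoods are merged.
For these we give a deterministic quasi-polynomial algorithm that removes at most
$(1+\epsilon)k$ substations and causes at least as much connectivity loss as any $k$
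substations can. Earlier guarantees for node removal lost a constant or logarithmic factor,
or required small treewidth. We show that the problem is NP-hard without the slack
$\epsilon$. The same guarantee holds for unserved demand, for network dismantling and for
minimum bisection with exact balance.
\end{abstract}

\maketitle

A transmission grid is useful only as long as it joins generators to consumers, and its
operators need to know how much of this function can be lost when a given number of
substations fail together. Albert, Albert and Nakarado \cite{aan} studied this question on a
model of the North American grid with 14,099 substations. They introduced the connectivity
loss as a measure of damage and compared four rules for removing transmission substations.
The most damaging was a cascade that repeatedly removes the ten nodes of highest load. It
brought the loss to almost $60\%$ after $2\%$ of these substations had failed. Such a curve
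proves that a grid is vulnerable. It cannot tell how much worse the worst case is, and it
cannot certify that a reinforced grid is safe.

Much effort has since gone into better removal rules \cite{dismantle}, which have no
worst-case guarantee, and into integer programs \cite{mip}, which have no useful bound on
their running time. For general graphs, polynomial algorithms with a relaxed damage target
come within a factor $O(\log N\log\log N)$ of the fewest nodes needed to reduce pairwise
connectivity \cite{dinh}, and within a logarithmic factor for breaking a graph into small
pieces \cite{lee}. For planar and minor-free graphs, balanced node separators can be
approximated within a constant, again with a relaxed target \cite{fhl}. Duan \cite{duan}
recently met the target exactly, for the problem of cutting a quota of terminals from one
root in a planar graph, at a factor $2\Delta$, where $\Delta$ is the largest degree of a
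removable node. Exact and near-exact algorithms are known when the treewidth is small
\cite{addis,knop}, but that of a planar network can be of order $\sqrt N$. For line removal,
Fox, Klein and Mozes \cite{fkm} reach a factor $1+\epsilon$ for planar bisection by giving up
exact balance; with exact balance the best ratio we know of is $O(\log N)$ \cite{racke}.
Here we obtain the factor $1+\epsilon$ for node removal, with no relaxation of the damage and
no bound on the degrees. The price is a running time that is quasi-polynomial rather than
polynomial.

We represent a grid as a network $G$ of nodes and lines. Node $v$ has integer weights
$g_v,d_v\ge0$, its generation and demand, and an integer cost $c_v\ge1$. We write $g(U)$,
$d(U)$ and $c(U)$ for sums over a set $U$. The size $N$ is the number of lines plus the sum
of all weights and costs. An \emph{attack} is a node set $S$. It disables every line at
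these nodes and divides $G$ into \emph{islands}, each attacked node being an island by
itself. The function that survives is
\begin{equation}
Q(S)=\sum_{\text{islands }W}\phi\big(g(W),d(W)\big).
\end{equation}
Here $\phi$ is any nonnegative integer function, computable in polynomial time, with
$\phi(g+g',d+d')\ge\phi(g,d)+\phi(g',d')$. Thus $\phi(0,0)=0$, and $Q$ cannot increase when
the islands are refined. If $g_v=1$ on the $N_g$ generators, $d_v=1$ on the $N_d$
distribution substations, all other weights vanish and $\phi=gd$, then the connectivity loss
of Ref.~\cite{aan} is
\begin{equation}
CL(S)=1-\frac{Q(S)}{N_gN_d}.
\end{equation}
We denote by $CL^*(k)$ the largest loss over all attacks of cost at most $k$.

In the transmission attacks of Ref.~\cite{aan} each transmission node has unit cost and the
other nodes are protected. Protected nodes fit our model as follows. Merge each connected
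set of them into one node with the summed weights, and let its cost be the total cost of its
neighbors (or $1$ if it has none). An attack on the merged node can be replaced by an attack
on its neighbors, which costs no more and gives finer islands. The optimum is therefore
unchanged, and we assume that this has been done.

First we show that the cascade can miss the worst case entirely. Join two generators $x$ and
$y$ by $r\ge2$ disjoint routes of $10,11,\dots,r+9$ transmission nodes. Attach two
transmission nodes $u_1,u_2$ to $x$, and $r$ further generators to each $u_i$. If $A$ nodes
have been used so far, attach $D=5A$ distribution substations to $y$. This network is planar
and has $O(r^2)$ nodes. The load of a node counts the shortest paths through it that start at
a generator. Each node of the shortest intact route has load at least $(2r+1)D$. No pair of
nodes has more than two shortest paths, so every other transmission node has load at most
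$rD+2(2r+2)A<(2r+1)D$. The cascade therefore spends ten removals on each route in turn, and
after $10(r-1)$ removals its loss is still zero. Removing only $u_1$ and $u_2$ gives
$CL=r/(r+1)$.

Our result rests on the geographic character of a grid. A graph has a $K_h$ \emph{minor} if
it contains $h$ disjoint, connected and pairwise adjacent vertex sets; planar graphs have no
$K_5$ minor. Since real lines cross, we allow the nodes to be grouped into connected
\emph{cells}. The \emph{cell graph} has a vertex for each cell and an edge for each pair of
cells joined by a line. We let $\kappa$ be an integer such that no cell costs more than
$\kappa$ times its cheapest node; in particular a cell has at most $\kappa$ nodes. A planar
network with arbitrary costs has $h=5$ and $\kappa=1$, with single nodes as cells. The
unit-cost square lattice with both diagonals has a crossing in every face, but $2\times2$
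cells staggered like bricks give it $h=5$ and $\kappa=4$.

\claim{Theorem}{Let a network be given with a division into cells whose cell graph has no
$K_h$ minor. For every $k\ge1$ and $0<\epsilon\le1$, a deterministic algorithm finds in time
\begin{equation}\label{time}
\exp\!\big[O(h^2\kappa^4\epsilon^{-3}\log^{10}N)\big]
\end{equation}
an attack $S$ of cost at most $(1+\epsilon)k$ such that $Q(S)\le Q(S^*)$ for every attack
$S^*$ of cost at most $k$. In particular,
\begin{equation}\label{sandwich}
CL^*(k)\le CL(S)\le CL^*\big((1+\epsilon)k\big).
\end{equation}}

The method has two sources. Cohen-Addad, Le, Pilipczuk and Pilipczuk \cite{clpp} embedded
minor-free metrics into graphs of polylogarithmic treewidth with expected distortion
$1+\epsilon$; see Ref.~\cite{le} for a recent improvement in the planar case. They route paths
through a few \emph{portals}, following Arora \cite{arora}, and refine the graph around many
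successive separators. R\"acke \cite{racke}, and in general form Andersen and Feige
\cite{af}, showed how reweighting turns statements about distances into statements about
cuts. For line failures these two results can probably be combined as they stand, although
we have not seen this done. Both concern edges, however, while a failing node cuts all of its
lines at one price. The new ingredients here are a separator lemma for node lengths
(Lemma~3) and a way of splitting nodes that loses no damage. Together they replace $G$ by a
list of tree-like networks on which the worst attack can be computed exactly. The proof is
self-contained.

We begin with an abstract graph $\Gamma$ with $n$ vertices and $m$ edges, which will later be
a part of the cell graph. Fix an integer $\Lambda\ge2\ln(n+1)$. Let the vertices outside an
excluded set $\Pi$ have positive costs $c_v$ and positive lengths $\ell_v$. The length of a
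path is the sum of $\ell_v$ over its vertices, both ends included. The \emph{mass} of a set is
$\mu(U)=\sum_{v\in U}c_v\ell_v$, and $\mu$ denotes an upper bound on the total mass. We write
$e(U)$ for the number of edges of $\Gamma$ with at least one end in $U$.

Take a connected set $W$ disjoint from $\Pi$ and a vertex $x\in W$, and let $\delta(v)$ be the
length of a shortest path from $x$ to $v$ inside $W$. Define the ball and the shell
\[
I_r=\{v\in W:\delta(v)\le r\},\qquad
\partial_r=\{v\in W:\delta(v)-\ell_v\le r<\delta(v)\}.
\]
For $r\ge0$ the set $I_r\cup\partial_r$ contains $x$ and all neighbors of $I_r$ in $W$. The
first lemma is the standard region-growing argument \cite{region}.

\claim{Lemma 1}{For every $R>0$ there is an $r\in[0,R)$ with
$c(\partial_r)\le\frac{\Lambda}{2R}\,[\mu(I_r\cup\partial_r)+\mu/n]$.}

To see this, put $F(r)=\mu/n+\int_0^r c(\partial_s)\,ds$. A vertex $v$ lies in $\partial_s$
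for $s$ in an interval of length $\ell_v$, and it contributes to $F(r)$ only if
$v\in I_r\cup\partial_r$. Hence $F(r)\le\mu/n+\mu(I_r\cup\partial_r)\le(n+1)F(0)$. If the
lemma failed, we would have $F'>(\Lambda/2R)F$ at all but finitely many points of $[0,R)$.
Then $F(R)>e^{\Lambda/2}F(0)\ge(n+1)F(0)$, a contradiction.

Only $O(n)$ values of $r$ have to be tried. We call the deletion of such a shell a
\emph{carving} of radius $R$ at $x$. If the sets $I_r\cup\partial_r$ of several carvings are
disjoint, there are at most $n$ of them, and so
\begin{equation}\label{carve}
\text{total cost of the shells}\le\Lambda\mu/R .
\end{equation}

Next we use the excluded minor. The following is a weighted form of the separator
constructions of Alon, Seymour and Thomas and of Plotkin, Rao and Smith \cite{ast}.

\claim{Lemma 2}{Let $\Gamma$ have no $K_h$ minor and let $R>0$. In $\Gamma-\Pi$ one can find,
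in polynomial time, a set $Z$ with $c(Z)\le\Lambda\mu/R$ and at most $h^2$ paths of length at
most $2R$, with union $T$, such that every component $W$ of $\Gamma-(\Pi\cup Z\cup T)$ has
$e(W)\le m/2$.}

Call a set $U$ heavy if $e(U)>m/2$. Two heavy sets touch a common edge, so they intersect or
are adjacent. We maintain a set $Z$ and disjoint, connected, pairwise adjacent sets
$C_1,\dots,C_j$ with union $T$, starting from $Z=\emptyset$ and $j=0$. As long as
$\Gamma-(\Pi\cup Z\cup T)$ has a heavy component $W$, necessarily unique, we apply the first
of these rules that is available.

(a) If some $C_i$ has no neighbor in $W$, drop it from the collection. The set $W$ remains
the heavy component.

(b) If the ball $I_R$ around some $x\in W$ is not heavy, carve at $x$ with radius $R$ and add
the shell to $Z$. Since $I_r$ is not heavy, any new heavy component lies in
$W\setminus(I_r\cup\partial_r)$.

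(c) Otherwise all balls $I_R$ are heavy, so any two vertices of $W$ are joined inside $W$ by a
path of length at most $2R$. Pick $x\in W$, join it by such a path to a neighbor of each $C_i$,
and let $C_{j+1}$ be the union of these paths. If $j=0$, take $C_1=\{x\}$.

Rules (b) and (c) shrink the heavy component, and (a) only undoes an earlier use of (c), so
the process stops after $O(n)$ steps. The $C_i$ form a $K_j$ minor. Hence $j<h$, and $T$
consists of at most $h^2$ paths. The carved sets are disjoint, so Eq.~(\ref{carve}) bounds
$c(Z)$. This proves Lemma~2.

The paths of Lemma~2 are short but may be very costly. We now show that there is a balanced
separator that is cheap once each of its vertices is discounted by its distance to a few
portals. For a portal set $\Pi$, let $\rho(v)=0$ on $\Pi$. Elsewhere let $\rho(v)$ be the
smaller of $1$ and the length of a shortest path from $v$ to $\Pi$.

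\claim{Lemma 3}{Let $\Gamma$ have $m\ge2$ edges and no $K_h$ minor. Let all its vertices have
positive costs and lengths $\ell_v\ge2^{-\Lambda}$, with total mass $\mu$, and let
$0<\eta<1$. In time polynomial in the input and $1/\eta$ one can find a set $\Pi$ of at most
$p=O(h^2\Lambda^5\eta^{-3})$ portals and a division of the edges into two classes, each of
size at most $3m/4$, such that
\begin{equation}\label{portal}
\sum_{b\in B}c_b\,\rho(b)\le\eta\mu .
\end{equation}
Here the boundary $B$ is the set of non-portal vertices that meet edges of both classes.}

Put $R=\lceil2\Lambda/\eta\rceil$ and $M=4\Lambda(8R+1)$. We build portal sets
$\emptyset=\Pi_0\subseteq\dots\subseteq\Pi_M=\Pi$, with corresponding functions
$1=\rho_0\ge\dots\ge\rho_M=\rho$. At time $t$ we give each $v\notin\Pi_t$ the \emph{rescaled}
cost $c_v\rho_t(v)$ and the rescaled length $\ell_v/\rho_t(v)$. This leaves its mass
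unchanged.

A path avoiding $\Pi_t$ is cut into \emph{segments} by repeatedly taking the longest initial
stretch of rescaled length at most $1/4$, or a single vertex if there is no such stretch. Two
consecutive segments have total rescaled length above $1/4$, so a path of rescaled length $a$
has at most $8a+1$ segments. Let $\sigma$ be a segment formed at time $s$, and let $t\le s$.
If $\sigma$ has more than one vertex, its original length satisfies
\begin{equation}\label{short}
\ell(\sigma)\le\tfrac14\max_\sigma\rho_s\le\tfrac14\max_\sigma\rho_t .
\end{equation}
Also $\rho_t(v)\le\rho_t(u)+\ell(\sigma)$ for $u,v\in\sigma$. Therefore every segment,
including a single vertex, satisfies
\begin{equation}\label{slow}
\min_\sigma\rho_t\ge\tfrac34\max_\sigma\rho_t .
\end{equation}

In round $t=0,\dots,M-1$ we apply Lemma~2 with the rescaled quantities, the excluded set
$\Pi_t$ and the radius $MR$. It returns a union of paths $T_t$ and a set $Z_t$ of rescaled cost
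at most $\eta\mu/(2M)$. We cut these paths into segments and add one vertex of each segment to
$\Pi_t$, obtaining $\Pi_{t+1}$. In all we create at most $Mh^2(16MR+1)=O(h^2\Lambda^5\eta^{-3})$
portals. A one-vertex segment becomes a portal, and on a longer segment
$\rho_{t+1}\le\ell(\sigma)$. By Eqs.~(\ref{short}) and (\ref{slow}),
\begin{equation}\label{third}
\rho_{t+1}(v)\le\rho_t(v)/3\qquad\text{for all }v\in T_t .
\end{equation}

From now on we use the rescaling of time $M$. We claim that a path which avoids $\Pi$ and has
rescaled length at most $R$ meets $T_t$ for at most $M/4$ values of $t$. Cut the path into at
most $8R+1$ segments. If a segment $\sigma$ meets $T_t$ at $u$, then Eqs.~(\ref{slow}) and
(\ref{third}) give
\[
\max_\sigma\rho_{t+1}\le\tfrac43\rho_{t+1}(u)\le\tfrac49\rho_t(u)\le\tfrac12\max_\sigma\rho_t .
\]
On $\sigma$ we always have $2^{-\Lambda}\le\rho_t\le1$, so this happens at most $\Lambda$ times.
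The claim follows because $(8R+1)\Lambda=M/4$.

Let $Z=\bigcup_tZ_t$. We deduce that every ball $I_R$, grown from a vertex $x$ inside a
connected set disjoint from $\Pi\cup Z$, has $e(I_R)\le3m/4$. Suppose not. For each edge
touching the ball, fix a path in the ball, of rescaled length at most $R$, from $x$ to an end
of that edge. For a given $t$, the paths that avoid $T_t$ all lie in one component of
$\Gamma-(\Pi_t\cup Z_t\cup T_t)$, so by Lemma~2 they account for at most $m/2$ edges. Thus more
than $m/4$ of the at most $m$ paths meet $T_t$. Averaging over $t$, some path meets $T_t$ for
more than $M/4$ values of $t$, contrary to the claim.

Now delete $\Pi\cup Z$. While some component $W$ has $e(W)>3m/4$, carve it with radius $R$ at
any vertex. By the last paragraph the next such component lies in
$W\setminus(I_r\cup\partial_r)$. So Eq.~(\ref{carve}) applies, and the shells have rescaled cost
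at most $\eta\mu/2$. Let $Z'$ be the union of $Z$ and these shells. Since $\rho\le\rho_t$, we
have $\sum_{v\in Z'}c_v\rho(v)\le\eta\mu$.

Finally, group the edges by the component of $\Gamma-(\Pi\cup Z')$ that they touch; an edge that
touches none is a group by itself. No group has more than $3m/4$ edges. If some group has at
least $m/4$, take it as the first class. Otherwise collect groups until their total first
reaches $m/4$. The remaining edges form the second class. Both classes have at most $3m/4$
edges and $B\subseteq Z'$, which proves Lemma~3.

If $\ell_v$ is read as the probability that $v$ is attacked, Eq.~(\ref{portal}) says that the
boundary is rarely cut off from the portals. We do not know the attack, so we remove the
lengths by reweighting \cite{racke,af}. Let $\Gamma$ now be a disjoint union of \emph{pieces}
without $K_h$ minors, with positive integer costs of total $\gamma$, and set
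$\Lambda=\lceil2\log_2(\gamma+1)\rceil$. A \emph{plan} specifies, for every piece with at least
two edges, at most $p$ portals and two edge classes of the sizes allowed in Lemma~3. It also
gives each boundary vertex $b$ either a path $P_b$ from $b$ to a portal, or no path. We say
that a vertex set $U$ \emph{exposes} $b$ if $b$ has no path or if $P_b$ meets $U$.

\claim{Lemma 4}{Given $q\ge1$, one can compute in time polynomial in $\gamma$ and $1/\eta$ a
list of plans with the following property. For every $U$ with $c(U)\le q$, there is a plan in
the list in which the vertices exposed by $U$ cost at most $6\eta q$ in total.}

Start with weights $w_v=1$, write $w=\sum_vw_v$, and repeat the following
$J=\lceil\gamma\Lambda/\eta\rceil$ times. Set
\[
\ell_v=\frac{q}{c_v}\Big(\frac{w_v}{w}+\frac1n\Big).
\]
The total mass is $2q$, and $\ell_v\ge\gamma^{-2}\ge2^{-\Lambda}$. Apply Lemma~3 to each piece
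with at least two edges. Give $b$ a shortest path to a portal if $\rho(b)<1$, and no path
otherwise, and record this plan. Let $z$ be the cost of the boundary vertices without a path,
and let $a_v\le\gamma$ be the cost of those whose path contains $v$. Summing Eq.~(\ref{portal})
over the pieces gives $z+\sum_va_v\ell_v\le2\eta q$. Hence
\[
z\le2\eta q,\qquad \sum_v w_va_v/c_v\le2\eta w .
\]
Multiply each $w_v$ by $1+a_v/(\gamma c_v)$, which multiplies $w$ by at most $1+2\eta/\gamma$.

Let $\bar a_v$ be the average of $a_v$ over the $J$ plans. Since $1+s\ge2^s$ for $0\le s\le1$,
at the end
\[
2^{J\bar a_v/(\gamma c_v)}\le w_v\le n\,e^{2\eta J/\gamma}
\le2^{\Lambda+3\eta J/\gamma}\le2^{4\eta J/\gamma},
\]
so $\bar a_v\le4\eta c_v$. In each plan the cost exposed by $U$ is at most
$z+\sum_{v\in U}a_v$. Its average over the list is therefore at most $6\eta q$, and Lemma~4
follows.

We can now simplify the network. During the process a network $H$ has \emph{finished} nodes
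and \emph{active} nodes. The active nodes are grouped into cells, and their cell graph is a
disjoint union of pieces. Initially $H=G$, all nodes are active, and there is one piece. A plan
for the active cell graph turns $H$ into a network $H'$ by three operations on each piece with
at least two edges.

(i) The nodes of the portal cells become finished.

(ii) Each boundary cell $b$ receives a duplicate $b'$, with the same internal lines and costs
but with zero weights. The lines that make up the second-class edges at $b$ are moved to $b'$.

(iii) We add one \emph{hub} node for each portal, and one spare hub. Hubs are finished, have
zero weight and may not be attacked. All nodes of $b$ and $b'$ are joined to the hub of the
portal at which $P_b$ ends, or to the spare hub if $b$ has no path.

The active cells of the piece now form two pieces, one for each edge class, with no line
between them; a cell without edges goes to the first. Each new piece is isomorphic to a
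subgraph of the old one, so it has no $K_h$ minor, and it has at most $3/4$ as many edges. Only
the original nodes carry weight. We therefore regard the islands of an attack on $H$ or $H'$ as
a partition of the original nodes, and this partition determines $Q$.

\claim{Lemma 5}{(A) For any plan, each attack $S'$ on $H'$ gives an attack $S$ on $H$ with
$c(S)\le c(S')$ whose islands refine those of $S'$. (B) Let $S$ be an attack on $H$ with
$c(S)\le k'$. For some plan in the list of Lemma~4 with $q=\kappa k'$, there is an attack $S'$
on $H'$ with $c(S')\le(1+12\eta\kappa)k'$ whose islands refine those of $S$.}

For (A), attack a node of $H$ whenever it or its new duplicate is in $S'$. A path in $H$ that
avoids $S$ can be followed in $H'$ while avoiding $S'$, by passing through a hub whenever it
must change between a node and its duplicate. So nodes that share an island of $S$ share an
island of $S'$.

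For (B), let $U$ be the set of active cells that meet $S$. Then $c(U)\le\kappa k'$, so in some
plan the exposed cells cost at most $6\eta\kappa k'$. Let $S'$ consist of $S$ and all nodes of
$b$ and $b'$ for every exposed $b$. This gives the stated cost. Consider a path in $H'$ between
two original nodes that avoids $S'$, and replace each new duplicate on it by the node it
copies. A boundary cell that meets $S$ is exposed, so no node of $S$ appears. Every step that
does not use a new hub becomes a line of $H$. A passage through a new hub joins two unexposed
cells whose paths end at the same portal. The cells on these two paths are connected and
untouched by $S$, so the passage can be replaced by a walk in $H-S$. Hence the ends of the path
share an island of $S$, which proves Lemma~5.

To prove the Theorem we may assume $k\le N$. Take
\[
L=\lceil\log_{4/3}N\rceil,\qquad \eta=\frac{\epsilon}{24\kappa L}.
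\]
Perform $L$ steps, using $k'=(1+12\eta\kappa)^tk$ in step $t=0,\dots,L-1$ and branching over
all plans in the list. A duplicated cell meets at least two edges, and the number of edges never
grows, so each step duplicates at most $N$ cells. All networks therefore have size polynomial
in $N$, and $\Lambda=O(\log N)$ throughout. We obtain $(N/\epsilon)^{O(\log N)}$ final networks.
Note that $(1+12\eta\kappa)^L\le e^{\epsilon/2}\le1+\epsilon$. By (B), for every attack $S^*$ on
$G$ of cost at most $k$, some final network has an attack of cost at most $(1+\epsilon)k$ whose
islands refine those of $S^*$. By (A), any attack on a final network can be carried back to $G$
without increasing its cost or $Q$. It remains to minimize $Q$ exactly on each final network,
over attacks of cost at most $(1+\epsilon)k$, and to return the best result.

In a final network every piece has at most one edge. Arrange its nodes in a rooted forest as
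follows. For a piece that was split, put its portal nodes and new hubs on a chain, and hang the
forests of the two resulting pieces below the chain. For a piece that was not split, put each
component, which has at most two cells, on a chain of its own. Every line then joins a node to
one of its ancestors, and the depth is at most
\begin{equation}
\tau=L(\kappa p+p+1)+2\kappa=O(h^2\kappa^4\epsilon^{-3}\log^9N).
\end{equation}

On such a forest the optimum is found by dynamic programming, much as in Ref.~\cite{addis}. A
\emph{labeling} marks some non-hub nodes as attacked and labels every other node with itself or
one of its ancestors, so that adjacent unattacked nodes have equal labels. Its value is the sum
of $\phi$ over the label classes and the attacked nodes. Each class is a union of components, so
the value is at least $Q$. Equality holds if each component is labeled with its highest node,
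which is an ancestor of all its other nodes. Thus it suffices to minimize the value.

For a node $v$ we keep a table indexed by three things: the labeling of the proper ancestors of
$v$, the cost spent in the subtree of $v$, and the totals of $g$ and $d$ that this subtree gives
to each proper ancestor's label. An entry is the least possible contribution of the attacked
nodes of the subtree and of the labels that belong to it. We compute the table by trying each
admissible state of $v$, combining the tables of its children one at a time, and then evaluating
$\phi$ on the class labeled $v$, which is now complete. The tables of the roots are combined in
the same way. Each table has $N^{O(\tau)}$ entries. This gives the running time (\ref{time}) and
completes the proof.

Running the algorithm for $k=1,2,\dots$ finds, within a factor $1+\epsilon$, the cheapest attack
that reaches any prescribed damage. Other choices of $\phi$ cover other common measures. The
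choice $\phi=\min(g,d)$ gives the demand that the islands can still serve. With $g_v=1$ on all
nodes, $\phi=g(g-1)/2$ gives pairwise connectivity \cite{dinh}, and $\phi=\max(0,g-s)$ with target
$Q=0$ gives dismantling into components of at most $s$ nodes \cite{dismantle,lee}. Taking $\phi=d$
for $g>0$ and $\phi=0$ otherwise counts the consumers that still reach some generator. For
polynomially bounded integer costs this lowers the factor $2\Delta$ of Ref.~\cite{duan} to
$1+\epsilon$, at the expense of quasi-polynomial time.

The proof also gives the factor $1+\epsilon$, in time (\ref{time}) with $\kappa=1$, for the
minimum bisection of a $K_h$-minor-free graph, $h\ge5$, with exact balance. Subdivide each edge
by a node of unit cost and zero weight. Give the original vertices unit weight and a cost above
twice the number of edges, so that they are never attacked. The property that the islands can be
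assembled into two halves of equal weight survives refinement, so Lemma~5 applies. In the dynamic
program we use just two labels and record the weight of the first.

The slack in the budget cannot be removed. Vertex cover is NP-complete on planar graphs
\cite{gjs}. Subdividing every edge twice raises the size of a minimum cover by exactly the number
of edges \cite{poljak}, and gives a planar graph with an evident proper coloring in three colors.
Make its vertices transmission nodes. Add three generators, join each to all nodes of one color,
and attach one distribution substation to each generator. Deleting the generators leaves a planar
graph, so there is no $K_8$ minor. A set of transmission nodes separates all three generators
exactly when it is a vertex cover. Hence $CL^*(k)=2/3$ if there is a cover of size $k$, and
$CL^*(k)\le4/9$ otherwise. With the budget kept at $k$, it is thus NP-hard even to come within
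less than $2/9$ of the worst loss. Unless every problem in NP has a quasi-polynomial algorithm,
the Theorem fails for $\epsilon=0$.

In conclusion, the worst-case connectivity loss of a minor-free grid can be bounded from both
sides. By Eq.~(\ref{sandwich}), the computed attack shows what $(1+\epsilon)k$ failures can do and
at the same time proves that no $k$ failures do more. The result is theoretical. The running time
(\ref{time}) is of no practical use at 14,099 nodes, and we report no new number for the North
American grid, nor have we measured its $h$ and $\kappa$. Like Ref.~\cite{aan}, we leave out line
capacities and power flow, which can change the picture considerably \cite{hines}. Whether the
same guarantee is possible in polynomial time remains open. A fast algorithm of this kind would
let planners certify a proposed reinforcement against all failures of a given size.

\end{document}
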